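\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Ha}{{\mathbb H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[The local-global principle for sphere packings]{The local-global principle for three-dimensional sphere packings with a congruence sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every sufficiently large admissible integer is a bend of an integral Kleinian packing of three-dimensional space, provided that one of its spheres is stabilized by a congruence group. The spheres are not required to touch. The proof combines Duke's theorem with the classification of joinings by Einsiedler and Lindenstrauss. As an application, we obtain the local-global principle for all packings cut out by congruence arrangements of hyperplanes in hyperbolic four-space.
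\end{abstract}
\maketitle

\section{Introduction}

A collection $\cP$ of round spheres in $\R^3\cup\{\infty\}$ bounding pairwise disjoint open balls is called a packing. The bend of a sphere is the reciprocal of its radius, with a negative sign if its ball contains $\infty$, and $\cP$ is \emph{integral} if all bends are integers. We call $\cP$ \emph{Kleinian} if a discrete, Zariski dense group $\Gamma$ of M\"obius transformations permutes its balls with finitely many orbits. This includes the crystallographic packings of Kontorovich and Nakamura \cite{KN} and the Kleinian packings of Kapovich and Kontorovich \cite{KK}. The basic arithmetic question about an integral packing is which integers occur as bends. A bend is certainly \emph{admissible}, that is, congruent to a bend modulo every positive integer. The local-global principle asserts that, conversely, every sufficiently large admissible integer is a bend.

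For Apollonian circle packings this principle was conjectured in \cite{GL}. Bourgain and Kontorovich \cite{BK} proved it up to a set of density zero, and Fuchs, Stange and Zhang \cite{FSZ} extended their result to other circle packings, but the conjecture itself was disproved by Haag, Kertzer, Rickards and Stange \cite{HK}. From dimension three on, the principle is expected to hold. Kontorovich \cite{Ko} established it for Soddy packings, and Dias \cite{Di} and Nakamura \cite{Na} treated orthoplicial packings. Jones \cite{Jo} has proposed to extend the argument to certain Kleinian packings in which a sphere is stabilized by a congruence subgroup of a Bianchi group. These works build on an observation of Sarnak \cite{Sa}: the bends of the spheres \emph{touching} a given sphere are shifted values of a quadratic form. In dimension three this form is quaternary, so that Kloosterman's method applies.

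In general, however, the spheres of a packing need not touch, and in dimension three their stabilizers may be cocompact. We give an argument that needs nothing beyond the congruence condition. An integral Kleinian packing determines a rational quadratic space of signature $(4,1)$, in which the spheres are vectors of norm one (Lemma \ref{rational}). We call $s\in\cP$ a \emph{congruence sphere} if $\Gamma$ contains the image of a congruence subgroup of $\Spin(s^\perp)$. If $s^\perp$ is isotropic, this spin group is $\SL_2$ over an imaginary quadratic field, and we recover the hypothesis mentioned above.

\begin{thm}\label{main}
Let $\cP$ be an integral Kleinian packing of $\R^3\cup\{\infty\}$ that contains a congruence sphere. Then the admissible integers form a finite union of residue classes, and every sufficiently large admissible integer is a bend of $\cP$. More precisely, if $O\subset\R^3$ is an open set meeting the limit set of $\Gamma$, then every admissible $N\geq N_0(\cP,O)$ is the bend of a sphere of $\cP$ contained in $O$.
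\end{thm}

Theorem \ref{main} does not settle the problem for all integral Kleinian packings in dimension three: we prove nothing if the stabilizer of every sphere is a noncongruence group. The number $N_0$ is not effective.

Instead of the spheres touching $s$, we use an orbit of spheres at a positive distance from $s$. Their bends are governed by the distances between two orbits of points in $\Ha^3$. Neither orbit is defined by congruences in general, so it does not suffice to represent a number by a ternary form. One has to control two classes of ternary lattices at once. Problems of this kind were solved by Aka, Einsiedler and Shapira \cite{AES} and by Aka, Luethi, Michel and Wieser \cite{ALMW} by means of Duke's theorem and the joinings theorem of Einsiedler and Lindenstrauss \cite{EL}, and we follow their strategy; see also \cite{KWY} for a related local-global principle. The method requires that two fixed primes split in the quadratic field attached to $N$, and that the two orthogonal groups involved are not isomorphic. Our main point is that $\Gamma$ leaves enough freedom in the choice of the two orbits to secure both conditions for every admissible $N$.

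The standard arithmetic construction of packings (cf.\ \cite{KK}) produces congruence spheres automatically.

\begin{thm}\label{arr}
Let $L$ be a lattice in a rational quadratic space of signature $(4,1)$, and let $\Lambda$ be a congruence subgroup of $\SO^+(L)$. Let $\mathcal R\subset L$ be a nonempty $\Lambda$-invariant set of vectors of norm one such that $|\ip{x}{y}|\geq1$ for all $x,y\in\mathcal R$. Let $\mathcal C$ be a connected component of the complement of the hyperplanes $x^\perp$, $x\in\mathcal R$, in $\Ha^4$, and let $\cP$ be the set of inward unit normals of its walls. If $b$ is an isotropic vector of the dual lattice of $L$ lying in the forward light cone, then every sufficiently large integer which belongs to
\[
\{\ip{v}{b}\,:\,v\in\cP\}
\]
modulo every positive integer belongs to this set.
\end{thm}

Every rational quadratic form of signature $(4,1)$ gives rise to such packings. For the form $x_0^2+7(x_1^2+x_2^2+x_3^2)-x_4^2$ no two of the spheres touch.

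\section{Quadratic spaces and toral measures}

For a quadratic space we write $Q(x)=\ip{x}{x}$. We denote by $\pi:\Spin\to\SO$ the covering map and by $\theta$ the spinor norm, whose kernel over a field is the image of $\pi$. We refer to \cite{OM,PR} for the standard facts on quadratic forms and algebraic groups used below.

We identify $\R^3\cup\{\infty\}$ with the set of rays in the forward light cone of $\R^{4,1}$. A vector $v$ with $Q(v)=1$ corresponds to the ball $\{\ip{v}{\cdot}<0\}$ and to its boundary sphere. Its bend is $\ip{v}{b}$, where $b$ is a fixed isotropic vector representing $\infty$. Two bounded balls with radii $r,r'$ and centers at distance $d$ satisfy
\begin{equation}\label{inv}
\ip{v}{v'}=\frac{r^2+r'^2-d^2}{2rr'}.
\end{equation}
Distinct members of a packing satisfy $\ip{v}{v'}\leq-1$, and at most one member has a negative bend. After passing to a subgroup of index at most two, we may assume that $\Gamma\subset\SO^+(4,1)$.

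\begin{lemma}\label{rational}
If $\cP$ is an integral Kleinian packing, then its $\Z$-span $L$ is a lattice in $\R^{4,1}$. The form $Q$ is rational on $V=L\otimes\Q$, and $b\in V$.
\end{lemma}

\begin{proof}
Since $\Gamma$ acts absolutely irreducibly, both $\cP$ and $\Gamma b$ span $\R^{4,1}$. As $\ip{L}{\Gamma b}\subset\Z$, the group $L$ is a lattice. The $\Gamma$-invariant bilinear forms make up a line, which is cut out by rational linear equations with respect to a basis of $L$. Hence $Q$ is a multiple of a form that is rational on $V$. It takes the value $1$ on $\cP$, so it is rational itself. Finally, $\ip{V}{b}\subset\Q$ implies $b\in V$.
\end{proof}

Let $\ell$ be an odd prime and let $M$ be a unimodular $\Z_\ell$-lattice of rank at least two. Then $M$ represents every unit, and $\theta(\SO(M))=\Z_\ell^\times\Q_\ell^{\times2}$. We write $\Spin(M)$ for the stabilizer of $M$ in $\Spin(M\otimes\Q_\ell)$.

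\begin{lemma}\label{witt}
Suppose that $M$ has rank at least four. Every primitive vector of $M$ is of the form $e+\epsilon f$ with $\epsilon\in\Z_\ell$ and $e,f\in M$ satisfying $Q(e)=Q(f)=0$, $\ip{e}{f}=1$. The group $\Spin(M)$ acts transitively on the primitive vectors of any given norm.
\end{lemma}

\begin{proof}
The lattice $M$ splits off a hyperbolic plane, and by Witt's theorem over $\Z_\ell$ the group $\mathrm O(M)$ is transitive on primitive vectors of a given norm. This gives the first assertion. The orthogonal complement of $e,f$ is unimodular of rank at least two. Its isometries can therefore be used to correct the determinant and the spinor norm.
\end{proof}

The spinor norm takes only finitely many values on $\Gamma\subset\SO(L)$. Thus the preimage of $\Gamma$ in $\Spin(V)(\Q)$ is Zariski dense. By the strong approximation theorem of Weisfeiler \cite{We} and Nori \cite{No}, its closure in $\Spin(V)(\A_f)$ is open. For the closure $\overline\Gamma$ of $\Gamma$ in $\prod_\ell\SO(L_\ell)$ this means that
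\begin{equation}\label{sa}
\overline\Gamma\supset\prod_\ell\pi(\Omega_\ell),
\end{equation}
where $\Omega_\ell$ is an open subgroup of $\Spin(V)(\Q_\ell)$, equal to $\Spin(L_\ell)$ for almost all $\ell$.

We need two equidistribution theorems. The first is the adelic form of Duke's theorem \cite{Du,DS,Iw}; see \cite{CU}, \cite[\S4]{ELMV} and \cite{ALMW}.

\begin{prop}\label{duke}
Let $W$ be a positive definite ternary quadratic space over $\Q$ and put $G=\SO(W)$. Let $P_n\subset W$ be rational planes for which the discriminants of the fields $\Q(\sqrt{-\det P_n})$ tend to $-\infty$. Put $T_n=\SO(P_n)$ and let $u_n\in G(\A)$ be arbitrary. Then every weak limit of the natural probability measures on the subsets $G(\Q)T_n(\A)u_n$ of $G(\Q)\backslash G(\A)$ is invariant under $\pi(\Spin(W)(\A))$.
\end{prop}

The second is a special case of \cite[Theorem 1.4]{EL}.

\begin{prop}\label{join}
Let $W_1,W_2$ be positive definite ternary quadratic spaces over $\Q$ such that $\SO(W_1)$ and $\SO(W_2)$ are not isomorphic over $\Q$. Let $S$ be a finite set of places containing $\infty$ and two distinct primes $p_1,p_2$. For $i=1,2$, let $Z_i$ be the quotient of $G_i^+=\pi(\Spin(W_i)(\Q_S))$ by an $S$-arithmetic lattice, and assume that the subgroup generated by the unipotent elements acts ergodically on $Z_i$. Let $\alpha_i:\Z^2\to G_i^+$ be a homomorphism acting ergodically on $Z_i$, such that $\alpha_i(k_1,k_2)$ has the eigenvalues $p_j^{2k_j},1,p_j^{-2k_j}$ at $p_j$ and is trivial at the other places. Then the product of the Haar measures is the only $(\alpha_1,\alpha_2)$-invariant probability measure on $Z_1\times Z_2$ that projects to the Haar measure on each factor.
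\end{prop}

Indeed, by \cite[Theorem 1.4]{EL} almost every ergodic component of such a measure is the invariant measure on an orbit of a conjugate of a finite index subgroup of $\mathbf L(\Q_S)$, where $\mathbf L$ is a $\Q$-subgroup of $\SO(W_1)\times\SO(W_2)$ projecting onto both factors. The factors are simple, adjoint and not isomorphic, so Goursat's lemma shows that $\mathbf L$ is the full product. The component is then invariant under all unipotent elements, and hence it is the product measure.

\section{Proof of Theorem \ref{main}}

We begin with a Hasse principle for distances in $\Ha^3$. Let $U$ be a rational quadratic space of signature $(3,1)$ and determinant $-D<0$, and let $x_1,x_2\in U$ have negative norm. Put
\[
H=\Spin(U),\qquad H_i=\Spin(x_i^\perp),\qquad G_i=\SO(x_i^\perp),
\]
so that $H_i$ and $G_i$ are the stabilizers of $x_i$ in $H$ and $\SO(U)$. We study the equation
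\begin{equation}\label{eq}
\ip{x_1}{hx_2}=m,\qquad h\in H,
\end{equation}
and set $\Delta(m)=m^2-Q(x_1)Q(x_2)$. If $h$ is a solution and $\Delta(m)\neq0$, then the plane $\{x_1,hx_2\}^\perp$ has determinant $D\Delta(m)$ modulo squares.

\begin{prop}\label{hasse}
Assume that $G_1$ and $G_2$ are not isomorphic over $\Q$. Let $K=\prod_\ell K_\ell$ be a compact open subgroup of $H(\A_f)$, and let $m_n$ be rational numbers with $\Delta(m_n)>0$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $m=m_n$, the equation \eqref{eq} is soluble in $H(\R)$ and in every $K_\ell$.
\item The discriminants of the fields $E_n=\Q(\sqrt{-D\Delta(m_n)})$ tend to $-\infty$.
\item There are distinct odd primes $p_1,p_2$ such that $-D\Delta(m_n)$ converges in $\Q_{p_j}$ to a nonzero square for $j=1,2$.
\end{enumerate}
Then, for infinitely many $n$, the equation \eqref{eq} with $m=m_n$ is soluble in $H(\Q)\cap K$.
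\end{prop}

\begin{proof}
We pass to subsequences freely. Fix a lattice $M\subset U$ and a finite set of places $S\supset\{\infty,2,p_1,p_2\}$ such that, for $\ell\notin S$, the lattice $M_\ell$ is unimodular and contains $x_1,x_2$, the norms $Q(x_i)$ are units, and $K_\ell=\Spin(M_\ell)$. Let $\Lambda$ consist of the elements of $H(\Q)$ which lie in $K_\ell$ for all $\ell\notin S$, and put $\Lambda_i=\Lambda\cap H_i(\Q)$. A positive rational number with even valuation at every prime is a square. Therefore:
\begin{equation}\label{lift}
\parbox{0.82\textwidth}{If $\gamma\in\SO(U)(\Q)$ preserves $M_\ell$ for all $\ell\notin S$ and has trivial spinor norm at all places of $S$, then $\gamma\in\pi(\Lambda)$.}
\end{equation}
We work on the compact spaces
\[
Y_i=\Lambda_i\backslash H_i(\Q_S),\qquad Z_i=Y_i/\{\pm1\}^S=\pi(\Lambda_i)\backslash\pi(H_i(\Q_S)).
\]
By (i), there is a solution $h_n$ of \eqref{eq} with $m=m_n$ in the open subgroup $K_S=H(\R)\times\prod_{\ell\in S,\,\ell<\infty}K_\ell$ of $H(\Q_S)$. Define
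\[
\cY_n=\{(\Lambda_1g_1,\Lambda_2g_2)\in Y_1\times Y_2\,:\,g_1h_ng_2^{-1}\in\Lambda\}.
\]
Each element $g_1h_ng_2^{-1}$ solves \eqref{eq}. If it lies in $\Lambda$ and $g_1,g_2\in K_S$, then it lies in $H(\Q)\cap K$. The condition $g_1,g_2\in K_S$ defines a nonempty open subset of $Y_1\times Y_2$ which does not depend on $n$. So it suffices to show that the closures of the sets $\cY_n$ converge to $Y_1\times Y_2$ in the Hausdorff topology along a subsequence.

We first exhibit the invariance of $\cY_n$. We may assume that the components of $h_n$ at $p_1$ and $p_2$ converge. By (iii), the planes $P_{n,j}=\{x_1,h_{n,p_j}x_2\}^\perp$ in $U\otimes\Q_{p_j}$ converge to a hyperbolic plane. For large $n$ they are hyperbolic as well, and we may choose convergent hyperbolic bases in them. These identify $\Spin(P_{n,j})$ with $\Q_{p_j}^\times$. Let $t_{n,j}$ be the element corresponding to $p_j$; it acts on $P_{n,j}$ with eigenvalues $p_j^{\pm2}$. For $k\in\Z^2$ put
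\[
\alpha_n(k)=(t,\,h_n^{-1}th_n)\in H_1(\Q_S)\times H_2(\Q_S),\qquad t=t_{n,1}^{k_1}t_{n,2}^{k_2}.
\]
Right multiplication by $\alpha_n(k)$ does not change $g_1h_ng_2^{-1}$, so it preserves $\cY_n$. Moreover, $\alpha_n$ converges pointwise to a homomorphism $\alpha$. Both spaces $x_i^\perp$ are isotropic at $p_1$, so that $H_i(\Q_{p_1})\cong\SL_2(\Q_{p_1})$. By strong approximation this group acts ergodically on $Y_i$. By the Howe--Moore theorem, $\alpha(1,0)$ is mixing on each $Y_i$, and hence ergodic on $Y_1\times Y_2$.

Next we construct points of $\cY_n$. Put $J_i=\prod_{\ell\notin S}\SO(M_\ell\cap x_i^\perp)$. The spinor norm induces continuous maps
\[
\theta:X_i=G_i(\Q)\backslash G_i(\A)/J_i\longrightarrow C=\A^\times\Big/\Q^\times\A^{\times2}\prod_{\ell\notin S}\Z_\ell^\times
\]
to a finite group. We claim that $\theta^{-1}(1)=Z_i$. The spinor norm is positive on $G_i(\R)$, and every positive rational number is a spinor norm from $G_i(\Q)$. Hence an element of $G_i(\A)$ with trivial image in $C$ lies in $G_i(\Q)\pi(H_i(\A))J_i$. By strong approximation this set equals $G_i(\Q)\pi(H_i(\Q_S))J_i$. Together with \eqref{lift}, this proves the claim.

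Fix $n$ for the moment. By (i), the space $x_1^\perp$ represents $-\Delta(m_n)/Q(x_1)$ over every completion of $\Q$, and thus over $\Q$. Hence there is $z\in U$ with $Q(z)=Q(x_2)$ and $\ip{x_1}{z}=m_n$. By Witt's theorem, $z=\rho x_2$ with $\rho\in\SO(U)(\Q)$. Define $\eta\in\SO(U)(\A)$ as follows. At the places of $S$ it equals $\pi(h_n)$. At $\ell\notin S$ it equals $\rho$ if $\rho$ preserves $M_\ell$, and otherwise it is the image of a solution of \eqref{eq} in $K_\ell$. By Witt's theorem again, there is $u_1\in G_1(\A)$ with $u_1\eta x_2=z$; we take its component to be trivial wherever $\eta$ equals $\rho$. Then $u_2=\rho^{-1}u_1\eta$ lies in $G_2(\A)$. Let $T=\SO(\{x_1,z\}^\perp)$, and for $t\in T(\A)$ put
\[
u_1(t)=tu_1,\qquad u_2(t)=\rho^{-1}t\rho\,u_2.
\]
Then
\begin{equation}\label{rel}
u_1(t)\,\eta\,u_2(t)^{-1}=\rho.
\end{equation}
Let $\mu_n$ be the image on $X_1\times X_2$ of the Haar probability measure of $T(\Q)\backslash T(\A)$ under $t\mapsto(u_1(t),u_2(t))$.

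Both $\theta(\eta)$ and $\theta(\rho)$ are trivial in $C$. By \eqref{rel}, the elements $u_1(t)$ and $u_2(t)$ therefore have the same image in $C$. On $T(\A)\cong\A_{E_n}^\times/\A^\times$ the spinor norm is the norm of $E_n/\Q$. For large $n$, the field $E_n$ ramifies at a prime outside $S$ by (ii), so $\theta:T(\A)\to C$ is onto by class field theory. It follows that $\mu_n(Z_1\times Z_2)=1/|C|$. Let $\nu_n$ be the restriction of $|C|\mu_n$ to $Z_1\times Z_2$. Its projection to $Z_i$ is $|C|$ times the restriction to $Z_i$ of the projection of $\mu_n$.

The measure $\nu_n$ is concentrated on the image of $\cY_n$. To see this, suppose that $u_i(t)=\gamma_i\pi(g_i)j_i$ with $\gamma_i\in G_i(\Q)$, $g_i\in H_i(\Q_S)$ and $j_i\in J_i$. By \eqref{rel},
\[
\gamma_1^{-1}\rho\gamma_2=\pi(g_1)\,j_1\eta j_2^{-1}\,\pi(g_2)^{-1}.
\]
By \eqref{lift}, the left-hand side belongs to $\pi(\Lambda)$. Comparing the components at $S$, we find $\zeta\in\{\pm1\}^S\subset H_1(\Q_S)$ with $\zeta g_1h_ng_2^{-1}\in\Lambda$. Thus $(\Lambda_1\zeta g_1,\Lambda_2g_2)$ is a point of $\cY_n$ above the given point of $Z_1\times Z_2$.

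We may now assume that $\nu_n$ converges weakly to a measure $\nu$, and that the closures of the sets $\cY_n$ converge to a compact set $\cY$. At $p_j$, the element $u_1$ maps $P_{n,j}$ onto $\{x_1,z\}^\perp$. In view of \eqref{rel}, right multiplication by $\pi(\alpha_n(k))$ thus amounts to a translation of $t$, and it preserves $\nu_n$. Hence $\nu$ and $\cY$ are invariant under $\alpha$. By (ii) and Proposition \ref{duke}, the measure $\nu$ projects to the Haar measures of $Z_1$ and $Z_2$. By Proposition \ref{join}, it is their product, and in particular it has full support. Consequently $\cY$ maps onto $Z_1\times Z_2$. This means that finitely many central translates of $\cY$ cover $Y_1\times Y_2$, so $\cY$ has positive Haar measure. By the ergodicity of $\alpha$ it has full measure. Since it is closed, $\cY=Y_1\times Y_2$.
\end{proof}

We return to the packing $\cP$. Let $\mathcal A$ be the closure of the set of bends in $\widehat\Z$, so that the admissible integers are the elements of $\mathcal A\cap\Z$. We shall prove the following statement.
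\begin{equation}\label{claim}
\parbox{0.82\textwidth}{If the integers $N_n$ tend to $+\infty$ and converge in $\widehat\Z$ to a point $\widehat N\in\mathcal A$, then infinitely many $N_n$ are bends of spheres of $\cP$ contained in $O$.}
\end{equation}
Since $\mathcal A$ is compact, \eqref{claim} implies the last assertion of Theorem \ref{main}. It also implies that $\mathcal A$ is open, for otherwise we could choose all $N_n$ outside $\mathcal A$. A compact open subset of $\widehat\Z$ is a finite union of residue classes. So the theorem follows from \eqref{claim}.

Let $s$ be a congruence sphere. Put $U=s^\perp\subset V$ and $M=L\cap U$, and let $H$ and $D$ be as above. By assumption there is a compact open subgroup $K=\prod_\ell K_\ell$ of $H(\A_f)$ with $\pi(H(\Q)\cap K)\subset\Gamma$. Choose a finite set of primes $\Sigma\ni2$ such that for $\ell\notin\Sigma$ the lattice $L_\ell$ is unimodular, $b$ is a primitive vector of $L_\ell$, the number $D$ is a unit, $\Omega_\ell=\Spin(L_\ell)$ and $K_\ell=\Spin(M_\ell)$. Since $Q(s)=1$, the lattice $M_\ell$ is then unimodular as well.

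For $v\in\cP$ and $w\in\Gamma b$ we write
\[
c=\ip{s}{v},\qquad a=\ip{s}{w},\qquad x_1=w-as,\qquad x_2=v-cs.
\]
These vectors lie in $U$, and $Q(x_1)=-a^2$, $Q(x_2)=1-c^2$. For $h\in H$, the equation
\begin{equation}\label{bend}
\ip{hv}{w}=N
\end{equation}
is equivalent to \eqref{eq} with $m=N-ca$, and $\Delta(m)$ equals
\[
\Delta_a(N):=N^2-2caN+a^2.
\]
We choose first $v$ and then $w$ in such a way that Proposition \ref{hasse} applies.

\begin{lemma}\label{nonisom}
Every $\Gamma$-orbit in $\cP$ contains a vector $v$ with $c<-1$ such that, for all $w\in\Gamma b$ with $a\neq0$, the groups $G_1$ and $G_2$ are not isomorphic.
\end{lemma}

\begin{proof}
Since $-D<0$, there is a prime $\ell\notin\Sigma$ such that $-D$ is not a square in $\Q_\ell$. Then $M_\ell$ is the orthogonal sum of a hyperbolic plane and an anisotropic unimodular binary lattice $B$. Take $y\in M_\ell$ with $Q(y)=1-(1+\ell)^2$, so that $(1+\ell)s+y$ has norm one. By Lemma \ref{witt} and \eqref{sa}, every $\Gamma$-orbit in $\cP$ comes arbitrarily close to this vector in $L_\ell$. It therefore contains a vector $v$ for which $1-c^2$ has $\ell$-adic valuation one. In particular $c^2\neq1$, and hence $c<-1$.

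By Witt's theorem, the complement of $x_2$ in $U\otimes\Q_\ell$ is isometric to $\langle c^2-1\rangle\perp(B\otimes\Q_\ell)$, which is anisotropic. The complement of $x_1$ in $U$ is the complement in $V$ of the hyperbolic plane spanned by $s$ and $w$. It is isotropic over $\Q_\ell$, because $V\otimes\Q_\ell$ has Witt index two. Thus $G_2(\Q_\ell)$ is compact and $G_1(\Q_\ell)$ is not.
\end{proof}

Take such a representative $v$ in each of the finitely many orbits. Since $\ip{\gamma v}{b}=\ip{v}{\gamma^{-1}b}$, the set $\mathcal A$ is the union of the compact sets $\ip{v}{\overline\Gamma b}$. Hence
\[
\widehat N=\ip{v}{\widehat w}
\]
for one of these $v$, which we now fix, and some $\widehat w\in\overline\Gamma b$. We enlarge $\Sigma$ so that $c$ and $1-c^2$ are units outside $\Sigma$. We are going to prescribe open sets $\cW_\ell\subset V\otimes\Q_\ell$ for $w$ at the primes of $\Sigma$ and at two further primes.

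Let $\ell\in\Sigma$. We may assume that $\widehat w_\ell$ is not in the span of $s$ and $v$. Indeed, the projection of the isotropic vector $\widehat w_\ell$ to $v^\perp$ is nonzero. By \eqref{sa} we can move it by an open subgroup of $\SO(v^\perp)(\Q_\ell)$ without changing $\ip{v}{\widehat w}$, and such a subgroup does not keep a nonzero vector on a line. The tangent space at $v$ to the orbit $Hv$ is $\{s,v\}^\perp$, and $\widehat w_\ell$ is not orthogonal to it. So $h\mapsto\ip{hv}{\widehat w_\ell}$ is a submersion at $h=1$. By the implicit function theorem there is an open neighborhood $\cW_\ell$ of $\widehat w_\ell$ such that \eqref{bend} is soluble in $K_\ell$ for all $w\in\cW_\ell$ and all $N$ that are $\ell$-adically close enough to $\widehat N$.

Next choose distinct primes $p_1,p_2\notin\Sigma$ modulo which $-D$ is a square. For $p\in\{p_1,p_2\}$ let $\cW_p$ consist of the vectors $w\in L_p$ with
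\[
\ip{s}{w}\equiv
\begin{cases}
1\pmod p&\text{if }p\mid\widehat N,\\
2c\widehat N\pmod p&\text{if }p\nmid\widehat N.
\end{cases}
\]
For $w\in\cW_p$, the number $\Delta_a(\widehat N)$ is congruent to $1$ in the first case and to $\widehat N^2$ in the second. Therefore
\begin{equation}\label{split}
-D\Delta_a(\widehat N)\in\Z_p^{\times2}\qquad(p=p_1,p_2).
\end{equation}
Since $M_p$ represents every unit, $\cW_p$ contains a primitive isotropic vector. By Lemma \ref{witt} and \eqref{sa} we can therefore replace the components of $\widehat w$ at $p_1$ and $p_2$ by elements of $\cW_{p_1}$ and $\cW_{p_2}$ without leaving $\overline\Gamma b$. It follows that some $\gamma_0\in\Gamma$ satisfies
\begin{equation}\label{cond}
\gamma^{-1}b\in\cW_\ell\qquad\text{for all }\ell\in\Sigma\cup\{p_1,p_2\}
\end{equation}
with $\gamma=\gamma_0$. As these conditions are open, they hold for all $\gamma\in\Gamma'\gamma_0$, where $\Gamma'$ is a suitable normal subgroup of finite index in $\Gamma$.

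The groups $\Gamma'$ and $\Gamma$ have the same limit set. It is not contained in a sphere, and the pairs of fixed points of loxodromic elements of $\Gamma'$ are dense in its square. Choose a loxodromic $\delta\in\Gamma'$ whose attracting point lies in $O$ and whose repelling point does not lie on the sphere $\gamma_0s$. For $\gamma=\delta^j\gamma_0$, the spheres $\gamma s$ shrink to a point of $O$ as $j\to\infty$. Put $w=\gamma^{-1}b$. Then $a$ is the bend of $\gamma s$, and $\ip{v}{w}$ is the bend of $\gamma v$. The bends of $\cP$ are bounded below, so $a\to+\infty$. For all large $j$ we thus have \eqref{cond} and
\begin{equation}\label{real}
\gamma s\subset O,\qquad a>0,\qquad\ip{x_1}{x_2}=\ip{v}{w}-ca>0.
\end{equation}

The roots of $\Delta_a$ are $a(c\pm\sqrt{c^2-1})$. Hence we can pick two large values of $j$, with bends $a$ and $a'$, such that the quartic $\Delta_a\Delta_{a'}$ has four distinct roots. By Siegel's theorem \cite{Si}, for each $\kappa\in\Q^\times$ there are only finitely many integers $N$ with $\Delta_a(N)\Delta_{a'}(N)\in\kappa\Q^{\times2}$. So the two sequences of fields
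\[
\Q\big(\sqrt{-D\Delta_a(N_n)}\big)\qquad\text{and}\qquad\Q\big(\sqrt{-D\Delta_{a'}(N_n)}\big)
\]
cannot both have bounded discriminants. After interchanging $a$ and $a'$ and passing to a subsequence if necessary, we may assume that $\Delta_a(N_n)>0$ and that the discriminants of the first sequence tend to $-\infty$. We fix the corresponding $\gamma$ and $w$, and put $m_n=N_n-ca$. Then condition (ii) of Proposition \ref{hasse} holds, and (iii) holds by \eqref{split}.

It remains to verify (i) for large $n$. By \eqref{real}, the function $h\mapsto\ip{x_1}{hx_2}$ on $H(\R)$ takes all values that are at least $\sqrt{Q(x_1)Q(x_2)}$, and $m_n\to+\infty$. For $\ell\in\Sigma$, solubility follows from the choice of $\cW_\ell$. Now let $\ell\notin\Sigma$. The vector $x_1$ is primitive in $M_\ell$: otherwise $\ell$ would divide $a^2=-Q(x_1)$, and $w=x_1+as$ would not be primitive in $L_\ell$. Write $x_1=e+\epsilon f$ as in Lemma \ref{witt}. The complement of $e,f$ in $M_\ell$ contains a vector $y$ whose norm is the unit $Q(x_2)$. The vector $z=m_nf+y\in M_\ell$ satisfies $Q(z)=Q(x_2)$ and $\ip{x_1}{z}=m_n$. By Lemma \ref{witt}, it is of the form $hx_2$ with $h\in K_\ell$.

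By Lemma \ref{nonisom} and Proposition \ref{hasse}, for infinitely many $n$ there is $h\in H(\Q)\cap K$ with $\ip{hv}{w}=N_n$. Since $\pi(h)\in\Gamma$, the sphere $\gamma hv$ belongs to $\cP$, and its bend is $\ip{hv}{\gamma^{-1}b}=N_n$. Moreover, $\ip{\gamma hv}{\gamma s}=c$. By \eqref{inv}, this sphere lies within distance $\mathcal O(1/N_n)$ of the fixed sphere $\gamma s\subset O$. It is therefore contained in $O$ for large $n$. This proves \eqref{claim} and completes the proof of Theorem \ref{main}.

\section{An Application}

For the packings in Theorem \ref{arr}, all hypotheses can be read off from the arrangement.

\begin{proof}[Proof of Theorem \ref{arr}]
Since $L$ is discrete, the hyperplanes $x^\perp$, $x\in\mathcal R$, form a locally finite family. Since $|\ip{x}{y}|\geq1$, any two of them are equal or disjoint. The open half-spaces behind the walls of $\mathcal C$ are therefore pairwise disjoint, and $\cP$ is a packing. If we let $b$ represent $\infty$, then its bends are the integers $\ip{v}{b}$.

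Let $\Gamma$ be the stabilizer of $\mathcal C$ in $\Lambda$. For $v\in\cP$, the component $\mathcal C$ is the only one adjacent to $v^\perp$ on the side determined by $v$. Hence every element of $\Lambda$ which maps some member of $\cP$ into $\cP$ belongs to $\Gamma$. This has two consequences. First, $\Gamma$ has finitely many orbits on $\cP$, because $\Lambda$ has finitely many orbits on the vectors of norm one in $L$. Secondly, $\Gamma$ contains the full stabilizer in $\Lambda$ of each $v\in\cP$, so every member of $\cP$ is a congruence sphere.

Finally, $\mathcal C$ has at least two walls. Otherwise it would be a half-space, and since $\Lambda$ is a lattice, every half-space meets a $\Lambda$-translate of any given hyperplane. By Borel's density theorem, the Lie algebra of the Zariski closure of $\Gamma$ thus contains two distinct conjugates of the maximal subalgebra $\mathfrak{so}(3,1)$ of $\mathfrak{so}(4,1)$. So $\Gamma$ is Zariski dense, and Theorem \ref{main} applies.
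\end{proof}

To obtain examples, let $V$ be any rational quadratic space of signature $(4,1)$. It is isotropic, so it contains a vector $s$ of norm one. Choose a lattice $L\ni s$ with $\ip{L}{L}\subset\Z$, let $\Lambda$ be the principal congruence subgroup of level $3$ in $\SO^+(L)$, and put
\[
\mathcal R=\{x\in s+3L\,:\,Q(x)=1\}.
\]
For $x,y\in\mathcal R$ we have $2-2\ip{x}{y}=Q(x-y)\equiv0\pmod9$. Thus $\ip{x}{y}$ is a nonzero integer, as required in Theorem \ref{arr}.

For instance, take $L=\Z^5$ with the form $x_0^2+7(x_1^2+x_2^2+x_3^2)-x_4^2$ and $s=(1,0,0,0,0)$. Since $7$ is not a sum of three rational squares, $s^\perp$ is anisotropic. By Witt's theorem, so is $v^\perp$ for every $v\in\cP$. If two spheres $v,v'$ touched, then $v+v'$ would be a nonzero isotropic vector in $v^\perp$. Hence the spheres of this packing are pairwise disjoint and have cocompact stabilizers, and every sufficiently large admissible integer is the bend of one of them.

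\begin{thebibliography}{99}

\bibitem{AES}
M.~Aka, M.~Einsiedler, and U.~Shapira, \emph{Integer points on spheres and their orthogonal lattices}, Invent. Math. \textbf{206} (2016), 379--396.

\bibitem{ALMW}
M.~Aka, M.~Luethi, Ph.~Michel, and A.~Wieser, \emph{Simultaneous supersingular reductions of CM elliptic curves}, J. Reine Angew. Math. \textbf{786} (2022), 1--43.

\bibitem{BK}
J.~Bourgain and A.~Kontorovich, \emph{On the local-global conjecture for integral Apollonian gaskets}, Invent. Math. \textbf{196} (2014), 589--650.

\bibitem{CU}
L.~Clozel and E.~Ullmo, \emph{\'Equidistribution de mesures alg\'ebriques}, Compos. Math. \textbf{141} (2005), 1255--1309.

\bibitem{Di}
D.~Dias, \emph{The local-global principle for integral generalized Apollonian sphere packings}, preprint, 2014.

\bibitem{Du}
W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.

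\bibitem{DS}
W.~Duke and R.~Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. \textbf{99} (1990), 49--57.

\bibitem{EL}
M.~Einsiedler and E.~Lindenstrauss, \emph{Joinings of higher rank torus actions on homogeneous spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 83--127.

\bibitem{ELMV}
M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel, and A.~Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. (2) \textbf{173} (2011), 815--885.

\bibitem{FSZ}
E.~Fuchs, K.~E. Stange, and X.~Zhang, \emph{Local-global principles in circle packings}, Compos. Math. \textbf{155} (2019), 1118--1170.

\bibitem{GL}
R.~L. Graham, J.~C. Lagarias, C.~L. Mallows, A.~R. Wilks, and C.~H. Yan, \emph{Apollonian circle packings: number theory}, J. Number Theory \textbf{100} (2003), 1--45.

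\bibitem{HK}
S.~Haag, C.~Kertzer, J.~Rickards, and K.~E. Stange, \emph{The local-global conjecture for Apollonian circle packings is false}, Ann. of Math. (2) \textbf{200} (2024), 749--770.

\bibitem{Iw}
H.~Iwaniec, \emph{Fourier coefficients of modular forms of half-integral weight}, Invent. Math. \textbf{87} (1987), 385--401.

\bibitem{Jo}
E.~Jones, \emph{The Kloosterman circle method and weighted representation numbers of positive definite quadratic forms}, Ph.D. thesis, Rutgers University, 2022.

\bibitem{KK}
M.~Kapovich and A.~Kontorovich, \emph{On superintegral Kleinian sphere packings, bugs, and arithmetic groups}, J. Reine Angew. Math. \textbf{798} (2023), 105--142.

\bibitem{KWY}
W.~Kim, A.~Wieser, and P.~Yang, \emph{Representations of binary quadratic forms by quaternary quadratic forms}, arXiv:2604.19437.

\bibitem{Ko}
A.~Kontorovich, \emph{The local-global principle for integral Soddy sphere packings}, J. Mod. Dyn. \textbf{15} (2019), 209--236.

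\bibitem{KN}
A.~Kontorovich and K.~Nakamura, \emph{Geometry and arithmetic of crystallographic sphere packings}, Proc. Natl. Acad. Sci. USA \textbf{116} (2019), 436--441.

\bibitem{Na}
K.~Nakamura, \emph{The local-global principle for integral bends in orthoplicial Apollonian sphere packings}, preprint, 2014.

\bibitem{No}
M.~V. Nori, \emph{On subgroups of $\mathrm{GL}_n(\mathbb F_p)$}, Invent. Math. \textbf{88} (1987), 257--275.

\bibitem{OM}
O.~T. O'Meara, \emph{Introduction to quadratic forms}, Grundlehren Math. Wiss., vol. 117, Springer, 1973.

\bibitem{PR}
V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Pure Appl. Math., vol. 139, Academic Press, 1994.

\bibitem{Sa}
P.~Sarnak, \emph{Letter to J.~Lagarias about integral Apollonian packings}, 2007.

\bibitem{Si}
C.~L. Siegel (under the pseudonym X), \emph{The integer solutions of the equation $y^2=ax^n+bx^{n-1}+\dots+k$}, J. London Math. Soc. \textbf{1} (1926), 66--68.

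\bibitem{We}
B.~Weisfeiler, \emph{Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. (2) \textbf{120} (1984), 271--315.

\end{thebibliography}
\end{document}
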